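\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb E}
\newcommand{\pp}{\mathbb P}
\newcommand{\rr}{\mathbb R}
\newcommand{\nn}{\mathbb N}
\newcommand{\cL}{\mathcal L}
\newcommand{\K}{\mathcal K}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\T}{\mathcal T}
\newcommand{\ii}{\mathbf i}
\newcommand{\dd}{\mathrm d}

\title{Gibbs characterization of the Airy$_\beta$ line ensemble}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

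\begin{abstract}
For every $\beta\ge1$ we characterize the Airy$_\beta$ line ensemble by a resampling rule and the shape of its top curve. The rule is the Brownian Gibbs property with an additional inverse square potential. We prove that an ensemble which obeys this rule, satisfies growth bounds locally in time, and has its top curve within $o(t^2)$ of a prescribed parabola is the parabolic Airy$_\beta$ line ensemble plus an independent affine function. Stationarity is not assumed, and the range $1\le\beta<2$, where the potential is attractive, is included.

As a by-product, the Airy$_\beta$ line ensemble is tail trivial and mixing.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the edge of the spectrum of random matrices at a general inverse temperature $\beta$. The largest eigenvalues converge to the Airy$_\beta$ point process, which can be described through the stochastic Airy operator \cite{RRV} or through the stochastic Airy semigroup of Gorin and Shkolnikov \cite{GS}. If the eigenvalues move according to Dyson Brownian motion, the limit is an infinite family of curves called the \emph{Airy$_\beta$ line ensemble}.

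\medskip

The introduction of \cite{GS} names three descriptions of the edge at $\beta=2$: correlation functions, Laplace transforms, and the Brownian Gibbs property. The third one says that the curves can be resampled as non-intersecting Brownian bridges, and it involves no formulas. That this property and stationarity determine the ensemble was a conjecture at the time, see \cite[Conjecture 3.2]{CH}. Aggarwal and Huang \cite{AH} proved it in a strong form, which replaces stationarity by an approximately parabolic top curve. Their theorem is now a basic tool for proving universality.

\medskip

For general $\beta$, the existence of the line ensemble was left open in \cite{GS}. It was established by Landon \cite{La} for $\beta\ge1$, and for all $\beta>0$ by Gorin, Xu, and Zhang \cite{GXZ}, who also computed the Laplace transforms. Huang and Zhang \cite{HZ} characterized the ensemble by a stochastic differential equation for its Stieltjes transform together with sharp asymptotics of the latter; see \cite{HXX} for applications. The hypotheses of that characterization prescribe the Markov evolution of the curves. How to extend the Gibbs description beyond $\beta=2$ is recorded as unknown in \cite[Section 1.3]{GXZ}.

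\medskip

We give such an extension, in the strong form, for all $\beta\ge1$. This is the whole range in which the curves of Dyson Brownian motion do not touch. The resampling rule weights non-intersecting Brownian bridges by the Calogero--Sutherland potential $\frac{\beta(\beta-2)}4\sum(x_i-x_j)^{-2}$, cf. \cite{Su}. The difficulty is that such a rule does not prescribe the drifts of the curves, which may be influenced by data at infinite time and depth. In \cite{AH} this influence is controlled by monotone couplings. For $\beta\neq2$ all pairs of curves interact, and for $\beta<2$ the potential is concave, so that the usual monotone couplings and convexity inequalities are lost. This includes $\beta=1$, the case of real symmetric matrices.

\medskip

Our proof compares an arbitrary Gibbs ensemble with Dyson Brownian motion at the level of drifts. It rests on two inequalities. First, the difference of the drifts always pushes the curves apart. Second, an explicit weighted sum of these differences has an expectation which increases in time. Together they show that a parabolic top curve forces the difference to vanish, after which \cite{HZ} can be applied. We borrow forward and backward drifts from stochastic mechanics \cite{Ne}, \cite{Za}, an integration by parts from \cite{Bi}, and the moment estimates for loop equations from \cite{BMP}. We also use a random walk of Helffer--Sj\"ostrand type \cite{HS}, which is familiar for Dyson Brownian motion from \cite{EY}.

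\medskip

\noindent{\bf Notation.} Throughout, $\beta\ge1$ is fixed and
\[
\theta=\beta/2,\qquad \gamma=\theta(\theta-1),\qquad \sigma=\theta^2/2 .
\]
The letter $C$ denotes a constant, and $\K\ge1$ denotes a random variable with finite moments of all orders. Both may change between occurrences. Unless stated otherwise, times range over a compact interval, on which $C$ and $\K$ may depend. We write $\|\cdot\|_p$ for the $L^p$ norm of a random variable.

\section{Setup and results}\label{S_setup}

By a \emph{line ensemble} we mean a random sequence $\cL_1>\cL_2>\cdots$ of continuous functions on $\rr$.

\begin{definition}\label{D_Gibbs}
A line ensemble is \emph{$\beta$-Gibbs} if the following holds for all $k\in\nn$ and $t_1<t_2$. Conditionally on all $\cL_i(t)$ with $(i,t)\notin\{1,\dots,k\}\times(t_1,t_2)$, the law of $\cL_1,\dots,\cL_k$ on $[t_1,t_2]$ has a density proportional to
\begin{equation}\label{weight}
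\mathbf 1_{\{\cL_1>\dots>\cL_{k+1}\text{ on }[t_1,t_2]\}}\,
\exp\bigg(-\frac{\beta(\beta-2)}4\int_{t_1}^{t_2}\sum_{i\le k}\sum_{j>i}\frac{\dd t}{(\cL_i(t)-\cL_j(t))^2}\bigg)
\end{equation}
with respect to $k$ independent standard Brownian bridges with the given endpoints.
\end{definition}

At $\beta=2$ this is the Brownian Gibbs property. As is customary for unbounded interactions of infinite range, we work with ensembles of controlled growth.

\begin{definition}\label{D_temp}
A line ensemble is \emph{tempered} if for every $T>0$ there are a constant $C$ and a random variable $\K$ with finite moments of all orders such that, for all $s\ne t$ in $[-T,T]$, $L\ge1$, and $k\in\nn$,
\begin{equation}\label{temp}
\#\{i:\cL_i(t)\ge-L\}\le\K L^{3/2},\qquad
|\cL_k(t)|+\frac{|\cL_k(t)-\cL_k(s)|}{|t-s|^{1/4}}\le\K k^{C}.
\end{equation}
\end{definition}

Nothing is assumed about the dependence of $C$ and $\K$ on $T$.

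\medskip

Next, set $\omega=\frac\theta2N^{-1/3}$ and consider the stationary solution of
\begin{equation}\label{DBM}
\dd x_i^N=\dd B_i+\theta\sum_{j\ne i}\frac{\dd t}{x_i^N-x_j^N}-\omega\,(x_i^N+2N^{2/3})\,\dd t,\qquad i=1,\dots,N.
\end{equation}
At each time this is the Gaussian $\beta$ ensemble in the edge scaling. As $N\to\infty$, the curves $x_i^N(t)$ converge in distribution, uniformly on compact sets, to $\mathcal A_i^\beta(\theta t)$, where $\mathcal A^\beta$ is the Airy$_\beta$ line ensemble in the normalization of \cite{HZ}; see \cite{La}, \cite{GXZ}, \cite{HZ}. Its parabolic version is
\[
\cL^\beta_i(t)=\mathcal A^\beta_i(\beta t/2)-\beta^2t^2/16 .
\]

\begin{proposition}\label{P_Airy}
$\cL^\beta$ is a tempered $\beta$-Gibbs line ensemble.
\end{proposition}

\noindent This is proved in Appendix \ref{S_app}. Our main result is the converse.

\begin{theorem}\label{T_main}
Let $\beta\ge1$, and let $\cL$ be a tempered $\beta$-Gibbs line ensemble such that
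\begin{equation}\label{parabola}
\E\,\big|\cL_1(t)+\beta^2t^2/16\big|=o(t^2)
\end{equation}
as $t\to\pm\infty$. Then there are random variables $\zeta_0$, $v$ such that $(\cL_i(t)-\zeta_0-vt)_{i\in\nn,\,t\in\rr}$ is independent of $(\zeta_0,v)$ and has the law of $\cL^\beta$.
\end{theorem}

The affine function cannot be avoided, since adding it preserves the Gibbs property. Parabolas of other curvatures reduce to this one by Brownian scaling.

\begin{rmk}
At $\beta=2$, the theorem of \cite{AH} needs no temperedness and only asks for \eqref{parabola} in probability. Thus, Theorem \ref{T_main} does not contain it, and is new for $\beta\ne2$. We do not remove the temperedness assumption. Nor do we treat $\beta<1$, where curves collide and Definition \ref{D_Gibbs} has to be changed.
\end{rmk}

Let $\mathcal E_n$ be the $\sigma$-algebra generated by all $\cL_i(t)$ with $i>n$ or $|t|\ge n$, and let $\T=\bigcap_n\mathcal E_n$ be the tail $\sigma$-algebra.

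\begin{corollary}\label{C_tail}
For $\beta\ge1$, the tail $\sigma$-algebra of $\cL^\beta$ is trivial, and $\mathcal A^\beta$ is mixing under time shifts. If $\cL$ is a tempered $\beta$-Gibbs line ensemble and $\cL(t)+\beta^2t^2/16$ is stationary, then $\cL$ has the law of $\cL^\beta$ plus an independent constant.
\end{corollary}

\noindent Theorem \ref{T_main} and Corollary \ref{C_tail} are proved in Section \ref{S_ident}. Ergodicity at $\beta=2$ goes back to \cite{CS}.

\medskip

The core of the argument is a statement about all tempered Gibbs ensembles. From now on we write
\[
x_i(t)=\cL_i(t)+\sigma t^2/2,\qquad x_{ij}=x_i-x_j,\qquad g_k=x_k-x_{k+1},\qquad r_j=x_1-x_j .
\]
Sums over the $r_j$ run over $j\ge2$. Under Dyson Brownian motion, the distance $r_j$ has the drift
\[
D_j=\frac{2\theta}{r_j}+\theta\sum_{l\ne1,j}\Big(\frac1{r_l}+\frac1{r_j-r_l}\Big),
\]
and this series converges absolutely under \eqref{temp}.

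\begin{theorem}\label{T_drift}
Let $\cL$ be a tempered $\beta$-Gibbs line ensemble.
\begin{enumerate}[(a)]
\item There are independent standard Brownian motions $B_i$ and adapted processes $e_j$ such that
\[
\dd r_j=\dd B_1-\dd B_j+(D_j+e_j)\,\dd t,\qquad 0=e_1\le e_2\le e_3\le\cdots .
\]
\item If \eqref{parabola} holds as $t\to+\infty$, then all $e_j$ vanish identically.
\end{enumerate}
\end{theorem}

\noindent We call $e_j$ the \emph{excess drift}. Parts (a) and (b) are proved in Sections \ref{S_sign} and \ref{S_vanish}, respectively. To pass from Theorem \ref{T_drift} to Theorem \ref{T_main} we use the main theorem of \cite{HZ} in the following form.

\begin{proposition}[\cite{HZ}]\label{P_HZ}
For $\tau\in\rr$, let $Y_\tau(z)=c(\tau)+\sum_i\big(\frac1{y_i(\tau)-z}-\frac{y_i(\tau)}{1+y_i(\tau)^2}\big)$, with real $c(\tau)$ and $y_i(\tau)$, be random functions which are continuous in $\tau$, locally uniformly in $\Im z>0$. Assume the following.
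\begin{enumerate}[(i)]
\item $\dd Y=\big(\frac{2-\beta}{2\beta}Y''+\frac12(Y^2)'-\frac12\big)\dd\tau+\dd M$, where the $M(z)$ are continuous martingales with $\dd\langle M(z),M(z')\rangle=\frac2\beta\sum_i(y_i-z)^{-2}(y_i-z')^{-2}\dd\tau$.
\item There are $\mathfrak d>0$, times $\tau_n\to-\infty$, and a tight sequence $C_n$ such that $y_i(\tau_n)\le C_n$ for all $i$, and $|Y_{\tau_n}(z)-\sqrt z|\le C_n(\Im\sqrt z)^{1-\mathfrak d}/\Im z$ whenever $\Im z\ge C_n\sqrt{(\Re z)_++1}$.
\end{enumerate}
Then the ordered poles $y_i(\tau)$ have the law of $\mathcal A^\beta$.
\end{proposition}

\section{A random walk on the curves}\label{S_sketch}

This section explains the idea of the proof of Theorem \ref{T_drift} and ignores all questions of convergence. The later sections do not rely on it.

\medskip

Write the drift of $\cL_i$ as $\theta\sum_{j\ne i}x_{ij}^{-1}+w_i$. The Gibbs property implies a stochastic Newton equation for this drift, which in terms of $w$ reads
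\[
\dd w_i=\theta\sum_{j\ne i}\frac{w_i-w_j}{x_{ij}^2}\,\dd t+\dd(\text{martingale}).
\]
Let a walker ride on the curves and jump from $i$ to $j$ at rate $\theta x_{ij}^{-2}$. The equation says that the value of $w$ seen by the walker is a martingale. Moreover, the mean displacement by jumps cancels the Dyson drift, so this martingale is the velocity of the walker. Two walkers started from $i$ and $i+1$ can be coupled so that they stay ordered. Their expected distance after time $T$ is $g_i+T(w_i-w_{i+1})$. Since it is non-negative for all $T$, we get $w_i\ge w_{i+1}$. This is part (a), with $e_j=w_1-w_j$.

\medskip

For part (b), consider
\[
\Phi_d=\sum_j\frac{e_j}{(d+r_j)^2},
\]
which measures the excess drift at distances $d$ and larger from the top curve. The time derivative of $\E\Phi_d$ has two terms. One is a sum of products of the forward and backward excess drifts. The other is the derivative, in the direction $e$, of an explicit function that increases in all gaps. Both are non-negative by (a). If the top curve is parabolic, the curves below must be dense enough to support it, and then the second term is at least of order $d^{-1/2}\,\E[\Phi_1-\Phi_d]$. Since $\E\Phi_d$ is bounded, the scales $d\le\eps t^2$ contribute little to $\Phi_1$ at large times $t$. Convexity in $d$ extends this to $d\le Kt^2$ for any $K$. On still larger scales the configuration has not moved since time $0$, so these contribute little as well. Hence, the non-negative increasing function $\E\Phi_1$ tends to $0$, and it must vanish.

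\medskip

In the actual proof, $\sum_jx_{ij}^{-1}$ diverges and we truncate the jumps of the walker. We also drop the term $j=2$ from $\Phi_d$, which makes the monotonicity exact for $\beta<2$.

\section{The sign of the excess drift}\label{S_sign}

In Sections \ref{S_sign}--\ref{S_ident}, $\cL$ is a tempered $\beta$-Gibbs line ensemble. By the Cameron--Martin formula, $x$ satisfies Definition \ref{D_Gibbs} with the additional factor $\exp(-\sigma\int\sum_{i\le k}x_i\,\dd t)$ in \eqref{weight}. Put
\[
\F_t=\bigcap_n\big(\sigma(x(u):u\le t)\vee\mathcal E_n\big),\qquad
\F^t=\bigcap_n\big(\sigma(x(u):u\ge t)\vee\mathcal E_n\big),
\]
and write $\E_t$, $\pp_t$ for conditioning on $\F_t$. Martingales refer to the usual augmentation of $\F_t$. The reversed ensemble $x(-t)$ is tempered and Gibbs as well. Objects built from it carry the superscript $-$ and are indexed by the original time; the forward ones sometimes carry $+$.

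Two facts are used without comment. By Doob's inequality, $\sup_t\E_t\K$ is again a variable of type $\K$. By a union bound, estimates $\|X_k\|_p\le C_pk^C$ for all $p$ imply $|X_k|\le\K k^{C+2}$.

\subsection{The Newton equation}

Suppose that a diffusion $y$ with drift $\nabla\log\Pi$ stays in the chamber $y_1>\dots>y_m$. By Girsanov's theorem, its law has the density
\begin{equation}\label{Girs}
\mathbf 1_{\{\text{no collision}\}}\,\frac{\Pi(y(t_2))}{\Pi(y(t_1))}\exp\Big(-\int_{t_1}^{t_2}\frac{\Delta\Pi}{2\Pi}\,\dd t\Big)
\end{equation}
with respect to Wiener measure. For $\beta\ge1$ this applies to Dyson Brownian motion (see \cite[Section 4.3]{AGZ}), for which $\Pi=\prod_{i<j}(y_i-y_j)^\theta$ and $\Delta\Pi/2\Pi=\gamma\sum_{i<j}(y_i-y_j)^{-2}$. Set $V_i=\sigma-2\gamma\sum_{j\ne i}x_{ij}^{-3}$.

\begin{lemma}\label{L_short}
Let $i\le m$, $0<s\le1$, and $\vartheta\in\{0,\theta\}$. Let $\xi(u)\in\rr^m$, $u\ge t$, start from the $i$-th unit vector and solve $\dot\xi_j=\vartheta\sum_{l\le m,\,l\ne j}(\xi_l-\xi_j)x_{jl}^{-2}$. Put $Y=\sum_j\xi_jx_j$ and $\Theta=\E_t[Y(t+2s)-2Y(t+s)+Y(t)]$.
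\begin{enumerate}[(a)]
\item If $\vartheta=\theta$ and $\delta=1\wedge g_m(t)$, then $|\Theta|\le\K(m/\delta)^Cs^2$.
\item If $\vartheta=0$ and $\delta=1\wedge\min_{j\le m}g_j(t)$, then $|\Theta-s^2V_i(t)|\le\K(m/\delta)^Cs^{2+\kappa}$ for a constant $\kappa>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $y$ solve $\dd y_j=\dd B_j+\vartheta\sum_{l\le m,\,l\ne j}(y_j-y_l)^{-1}\dd u$, starting from $x_1(t),\dots,x_m(t)$, and put $y_l=x_l$ for $l>m$. Let $U=\sigma\sum_{j\le m}y_j+\gamma\sum(y_j-y_l)^{-2}$, where the last sum is over $j\le m<l$ in (a) and over $j\le m$, $j<l$ in (b). Apply the Gibbs property on $[t,t+3]$ and \eqref{Girs}. The conditional law of the first $m$ curves on $[t,t+2s]$ then has, on the event of non-intersection, a density $h(y(t+2s))e^{-\int U}$ with respect to the law of $y$, with a measurable $h\ge0$.

Build $\xi$ and $Y$ from $y$. Then $\xi$ is a probability vector and $\dd Y=\xi\cdot\dd B$. Let $\chi(u)=s-|u-t-s|$, and replace $B$ by $B+\eps\int\dot\chi\xi\,\dd u$. The derivative of $y$ in $\eps$ at $0$ is $\chi\xi$. The difference quotients are bounded, because the drift of $y$ is the gradient of a concave function. Differentiating Girsanov's formula gives
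\[
\E\Big[H(y)\int\dot\chi\,\dd Y\Big]=\E\big[\partial_{\chi\xi}H(y)\big]
\]
for bounded Lipschitz functionals $H$. If $H$ is not differentiable, this holds as a pair of inequalities with the upper and lower derivatives.

Let $O=\max_{j\le m+1}\sup_{u\in[t,t+2s]}|y_j(u)-y_j(t)|$. Let $G\in[0,1]$ be a smooth function of $O/\delta$ which equals $1$ for $O\le\delta/8$ and $0$ for $O\ge\delta/4$. Take $H=G\,e^{-\int U}h(y(t+2s))$. Since $\chi(t+2s)=0$, the factor $h$ is not differentiated, and the resulting inequality extends from smooth to measurable $h$. It reads
\[
\Big|\E_t\Big[G\Big(Y(t+2s)-2Y(t+s)+Y(t)-\int\chi\,\xi\cdot\nabla U\,\dd u\Big)\Big]\Big|\le\frac{Cs}\delta\,\pp_t(O\ge\delta/8).
\]
By \eqref{temp}, $O\ge\delta/8$ forces $1\le\K(m/\delta)^Cs^3$. This bounds the right-hand side, as well as the cost of removing $G$ from the terms with $Y$. On $\{G>0\}$ we have $|\nabla U|\le\K(m/\delta)^C$, and (a) follows. In (b), $\xi\cdot\nabla U=V_i$ and $\int\chi=s^2$. Cut the series for $V_i$ at $j=s^{-\kappa}$ with a small $\kappa$. The H\"older bound for the head and the counting bound for the tail give $|V_i(u)-V_i(t)|\le\K(m/\delta)^Cs^\kappa$ on $\{G>0\}$. This proves (b).
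\end{proof}

\begin{proposition}\label{P_Newton}
There are independent standard Brownian motions $B_i$ and adapted c\`adl\`ag processes $b_i$ such that $b_i(t)$ is also $\F^t$-measurable, and
\begin{equation}\label{Newton}
\dd x_i=\dd B_i+b_i\,\dd t,\qquad \dd b_i=V_i\,\dd t+\dd(\text{local martingale}).
\end{equation}
Moreover, for all $i\le m$,
\begin{equation}\label{b_bound}
\Big|b_i-\theta\sum_{j\le m,\,j\ne i}x_{ij}^{-1}\Big|\le\K\Big(\frac m{1\wedge g_m}\Big)^C .
\end{equation}
\end{proposition}

\begin{proof}
Let $t$ be dyadic and let $s$ run over negative powers of $2$. Summing Lemma \ref{L_short}(b) over the scales shows that $b_i(t)=\lim_{s\to0}s^{-1}\E_t[x_i(t+s)-x_i(t)]$ exists, and that
\begin{equation}\label{Taylor}
\big|\E_t[x_i(t+s)-x_i(t)]-sb_i(t)-\tfrac12s^2V_i(t)\big|\le\K(m/\delta)^Cs^{2+\kappa}.
\end{equation}
Given $\mathcal E_n$, the first $n$ curves form a Markov process on $(-n,n)$. By backward martingale convergence, $\E_t\,x_i(t+s)$ is therefore $\F^t$-measurable, and so is $b_i(t)$.

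In the same way, Lemma \ref{L_short}(a) bounds $s^{-1}\E_t[Y(t+s)-Y(t)]$ by the right-hand side of \eqref{b_bound}. As $s\to0$, the quotient $s^{-1}(Y-x_i)(t+s)$ tends to $-\theta\sum_{j\le m,\,j\ne i}x_{ij}^{-1}$. It is dominated by $\K(m/(1\wedge\min_{j\le m}g_j(t)))^C$, since either the gaps stay above half of their initial values or $s^{-1}$ obeys such a bound. This gives \eqref{b_bound}.

Fix $m\ge i$, $\eps>0$, and a starting time, and let $\tau_\eps$ be the first time at which $\min_{j\le m}g_j\le\eps$. Put $\bar b=b_i\mathbf 1_{\{\min_{j\le m}g_j\ge\eps/2\}}$, so that $|\bar b|\le\K$. Apply \eqref{Taylor} on $[t,t+s]$, $[t+s,t+2s]$, and $[t,t+2s]$. On $\{t<\tau_\eps\}$ this yields
\[
\big|\E_t[\bar b(t+s)-\bar b(t)]-sV_i(t)\big|\le\K s^{1+\kappa}.
\]
Now sum $\bar b(t+s)-\bar b(t)-sV_i(t)$ over the points $t<\tau_\eps$ of the grid with mesh $s$. The partial sums are bounded in $L^2$ and form a martingale up to an error $O(s^\kappa)$. A weak limit as $s\to0$ is a martingale which agrees with the increments of $b_i-\int V_i$ before $\tau_\eps$. Since $\tau_\eps\to\infty$ as $\eps\to0$, the right limits of $b_i$ along dyadic times define a c\`adl\`ag process satisfying the second equation in \eqref{Newton}. It inherits \eqref{b_bound} and the $\F^t$-measurability.

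The same summation applied to \eqref{Taylor} shows that the $x_i-\int b_i$ are continuous local martingales. Their brackets are $\delta_{ij}\,\dd t$, by absolute continuity with respect to Brownian bridges. L\'evy's theorem finishes the proof.
\end{proof}

\subsection{The walk with truncated jumps}

Fix a smooth odd function $\phi$ on $\rr\setminus\{0\}$ which is convex and non-increasing on $(0,\infty)$, vanishes on $[1,\infty)$, and for which $\phi(r)-1/r$ is linear near $0$. For instance, take $\phi''\ge0$ on $(0,\infty)$ to be equal to $2r^{-3}$ near $0$, zero for $r\ge1$, and such that $\int_0^\infty r(\phi''-2r^{-3})\,\dd r=0$. For $L\in\nn$ put $\phi_L(r)=\phi(r/L)/L$ and
\[
w_i=w_i^L=b_i-\theta\sum_{j\ne i}\phi_L(x_{ij}),\qquad k_{ij}=-\theta\phi_L'(x_{ij})\ge0 .
\]
The least $m\ge i$ with $g_m\ge m^{-2}$ satisfies $x_m\ge x_i-2$, hence $m\le\K i^C$. With this $m$, \eqref{b_bound} gives the first of the bounds
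\begin{equation}\label{w_bound}
|w_i^L|\le\K(iL)^C,\qquad \int\frac{\dd t}{g_k}\le\K k^C .
\end{equation}
For the second, sum $\dd x_i=\dd B_i+b_i\,\dd t$ over $i\le k$ and use $\sum_{i\le k}(b_i-w_i^1)\ge\theta\phi(g_k)$.

It\^o's formula and \eqref{Newton} give
\begin{equation}\label{w_eq}
\dd w_i=\Big(F_i+\sum_jk_{ij}(w_i-w_j)\Big)\dd t+\dd(\text{local martingale}),
\end{equation}
where $F_i$ is $\sigma$ plus the derivative in $x_i$ of the formal sum
\[
\sum_{j<l}\big(\gamma x_{jl}^{-2}-\theta^2\phi_L(x_{jl})^2-\theta\phi_L'(x_{jl})\big)-\theta^2\sum_{j<l<n}\ \sum_{\rm cyclic}\phi_L(x_{jl})\phi_L(x_{jn}).
\]
The poles cancel in the two-body term. The three-body term is a smooth antisymmetric function divided by the Vandermonde determinant, so it is smooth too. It vanishes unless the three points are within $2L$ of each other.

Given $x$, let $I(t)$ be the Markov chain with jump rates $k_{ij}(t)$, driven by independent Poisson clocks. We always stop it when $x_I$ gets below a fixed level, so that it visits finitely many curves. Put $J_i=\theta\sum_{j\ne i}(r\phi_L)'(x_{ij})$. By \eqref{w_eq},
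\begin{equation}\label{walk}
\dd w_I=F_I\,\dd t+\dd(\text{martingale}),\qquad \dd x_I=(w_I+J_I)\,\dd t+\dd\mathcal N,
\end{equation}
where $\mathcal N$ is a martingale with jumps of size at most $L$. The stopped processes are true martingales by \eqref{w_bound}. For each fixed $M$, scaling and \eqref{temp} give, for curves above $-ML$,
\begin{equation}\label{coeff}
|F_i|+|J_i|\le\K L^{1/2},\quad |F_i-F_j|+|J_i-J_j|\le\K L^{-1/2}|x_{ij}|,\quad \dd\langle\mathcal N\rangle\le\K L^{3/2}\dd t .
\end{equation}
Here $\K$ does not depend on $L$. The next two lemmas show that the walker does not escape downwards, although \eqref{w_bound} allows very large velocities.

\begin{lemma}\label{L_upper}
For all $M,T,\delta>0$ we have $w_i^L(t)\le\delta L+\K L^{3/4}$ whenever $|t|\le T$ and $x_i(t)>-ML$.
\end{lemma}

\begin{proof}
Let $h>0$ and $\alpha\ge1$. Suppose that $w_j\le\K L^\alpha$ for curves above $-(M+5)L$ and times in $[-T,T+h]$. We claim that, for $|t|\le T$ and $x_i(t)>-ML$,
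\begin{equation}\label{iter}
w_i(t)\le ML/h+\K L^{\alpha-1/4}.
\end{equation}
Start the walker from $i$ at time $t$. Stop it at the first time $\tau$ at which one of the following occurs: $\tau=t+h$; or $x_I\le-(M+1)L$ and $w_I\le0$; or $x_I\le-(M+3)L$. Let $A$ be the event that the third alternative holds.

On $A$, after its last visit above $-(M+1)L$, the walker descends by at least $L$ while $w_I>0$. So $\mathcal N$ drops by at least $L-\K L^{1/2}$, and Doob's inequality gives $\pp_t(A)\le\K L^{-1/2}$. It follows that $\E_t[\K\mathbf 1_A]\le L^{1/4}\pp_t(A)+L^{-1/4}\E_t\K^2\le\K L^{-1/4}$. By \eqref{walk}, $w_i(t)\le\E_t\,w_I(u\wedge\tau)+\K L^{1/2}$. Averaging over $u\in[t,t+h]$ we get
\[
w_i(t)\le\frac1h\,\E_t\int_t^\tau w_I\,\dd u+L^\alpha\,\E_t[\K\mathbf 1_A]+\K L^{1/2}.
\]
By \eqref{walk} and $x_I\le x_1$, the first term is at most $ML/h+\K L^{1/2}$. This proves \eqref{iter}.

Start from \eqref{w_bound} on $[-T,T+1]$ and apply \eqref{iter} a finite number $n$ of times with $h=1/n$. This gives $w_i\le\K L$ for all $M$ and $T$. One more application, with $h=M/\delta$, proves the lemma.
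\end{proof}

\begin{lemma}\label{L_conf}
Fix $i$, $T$, and $n$. Let $\tau$ be the first time at which the walker started from $i$ at time $0$ has $x_I\le-ML$. If $M$ is large enough, then $\pp(\tau\le T)=O(L^{-n})$.
\end{lemma}

\begin{proof}
We discard events of the form $\{\K>L^{1/8}\}$, whose probabilities decay faster than any power of $L$. In particular, $x_i(0)\ge-L$, and at most $L^2$ curves get above $-ML$. For $t\le T$ put $\mu(t)=\pp(\tau>t,\ x_I(t)\le-(M-2)L)$.

The rates $k_{jl}$ are symmetric, so a path of the walker has the same weight as its reversal. Hence, $\mu(t)$ is at most the sum over $j\le L^2$ of the probabilities that the backward walker started from $j$ at time $t$ stays above $-ML$ and climbs by $(M-3)L$. By Lemma \ref{L_upper} for the reversed ensemble, its drift contributes at most $L$. Its martingale part has jumps of size at most $L$ and bracket at most $L^{7/4}$. The Bennett--Freedman inequality $\pp(\sup\mathcal N\ge\lambda,\ \langle\mathcal N\rangle\le\rho)\le(3\rho/\lambda L)^{\lambda/L}$, with $\lambda=(M-4)L$, gives $\mu(t)=O(L^{3-M/4})$.

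Let $\chi\ge0$ be smooth, equal to $0$ above $-(M-1)$ and to $1$ below $-M$. The drift of $\chi(x_I/L)$ vanishes unless $x_I\le-(M-2)L$. By \eqref{w_bound} it is at most $\K L^C$, with $C$ independent of $M$. Thus, $\pp(\tau\le T)=O(L^{C+4-M/4})$.
\end{proof}

\subsection{Proof of Theorem \ref{T_drift}(a)}

Set $e_1=0$ and $e_j=b_1-b_j-D_j$. The function $1/r-\phi_L(r)$ is smooth, with derivative $O((L+|r|)^{-2})$. Therefore, for $i<j$,
\begin{equation}\label{w_vs_e}
\big|(w_i^L-w_j^L)-(e_j-e_i)\big|\le\K j^CL^{-1/2}x_{ij}.
\end{equation}
We show that $e_{i+1}\ge e_i$ at time $0$. Other times are treated in the same way.

Couple walkers $I\le I'$ started from $i$ and $i+1$ as follows. To a curve outside of $[I,I']$ they jump together at the smaller of their two rates, and the closer walker jumps alone at the remaining rate. To a curve in $[I,I']$ they jump separately. After meeting they move together. Since $|\phi_L'|$ is non-increasing on $(0,\infty)$, each walker has the correct rates and the order is preserved. Stop both at the time $\tau$ of Lemma \ref{L_conf} for $I'$, with $M$ large.

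For $A\in\F_{0+}$ put
\[
\mathsf x(t)=\E[\mathbf 1_A(x_I-x_{I'})(t\wedge\tau)]\ge0,\qquad \mathsf w(t)=\E[\mathbf 1_A(w_I-w_{I'})(t\wedge\tau)] .
\]
We use \eqref{walk} and \eqref{coeff}. By \eqref{w_bound} and Lemma \ref{L_conf}, the events $\{\tau\le T\}$ and $\{\K>L^{1/4}\}$ contribute $o(1)$ as $L\to\infty$. So, for $t\le T$,
\[
|\mathsf w(t)-\mathsf w(0)|+\Big|\mathsf x(t)-\mathsf x(0)-\int_0^t\mathsf w\Big|\le L^{-1/4}\int_0^t\mathsf x+o(1).
\]
Gronwall's inequality and \eqref{w_vs_e} now give
\[
0\le\lim_{L\to\infty}\mathsf x(T)=\E[\mathbf 1_A\,g_i(0)]+T\,\E[\mathbf 1_A(e_{i+1}-e_i)(0)] .
\]
Since $T$ and $A$ are arbitrary, $e_{i+1}\ge e_i$. \qed

\section{Vanishing of the excess drift}\label{S_vanish}

\subsection{Identities for linear statistics}

Let $\psi$ be smooth and compactly supported on $[0,\infty)$. The statistic $f=\sum_j\psi(r_j)$ has the drift $\G f+\sum_je_j\psi'(r_j)$, where
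\begin{equation}\label{gen}
\G f=\sum_j\big(\psi''(r_j)+\psi'(r_j)D_j\big)=\sum_jT_1(r_j)+\theta\sum_{j<l}T_2(r_j,r_l),
\end{equation}
with $T_1(r)=\psi''(r)+2\theta\psi'(r)/r$ and
\begin{equation}\label{T2}
T_2(r,\rho)=\frac{\psi'(r)}\rho+\frac{\psi'(\rho)}r+\frac{\psi'(r)-\psi'(\rho)}{r-\rho}=\frac{r^2\psi'(r)-\rho^2\psi'(\rho)}{r\rho\,(r-\rho)} .
\end{equation}
We write $\partial_e=\sum_je_j\,\partial/\partial r_j$.

\begin{lemma}\label{L_int}
For $k\in\nn$ and $R,p\ge1$,
\[
\int\frac{e_{k+1}-e_k}{g_k^2}\,\dd t\le\K k^C,\qquad \Big\|\int\sum_{R\le r_j\le2R}e_j\,\dd t\Big\|_p\le C_pR^{5/2}.
\]
In particular, $\int\sum_je_j(1+r_j)^{-3}\dd t\le\K$.
\end{lemma}

\begin{proof}
Sum \eqref{w_eq} with $L=1$ over $i\le k$. By \eqref{w_bound} and \eqref{w_vs_e}, the increasing process $\int\sum_{i\le k<j}k_{ij}(e_j-e_i)\,\dd t$ differs from a local martingale by at most $\K k^C$. Garsia's lemma \cite[VI.99]{DM} bounds its moments and gives the first claim.

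For the second, take $\psi(r)=\chi(r/R)$, where $\chi$ is non-increasing, constant on $[0,1/2]$, zero on $[3,\infty)$, and $\chi'\le-1$ on $[1,2]$. Then $f\le\K R^{3/2}$ and $|\nabla f|\le\K R^{1/2}$, while \eqref{T2} gives $|\G f|\le\K R(1+1/g_1)$. Since all $e_j\ge0$, It\^o's formula yields the bound.
\end{proof}

\begin{lemma}\label{L_Ito}
Let $f=\sum_{l>n}\varphi(x_1,\dots,x_n;r_l)$, where $\varphi$ is smooth away from collisions. Suppose that each derivative of $\varphi$ which has order $k\ge0$ in the last variable is $O(r^{-2-k})$ as $r\to\infty$, locally uniformly in the others. Then $f$ is a semimartingale. Its drift is the $N\to\infty$ limit of the drift given by It\^o's formula for the first $N$ curves, with $b_i$ replaced by
\[
\theta\sum_{j\le N,\,j\ne i}x_{ij}^{-1}+\Big(b_1-\theta\sum_{j\le N}r_j^{-1}\Big)-e_i .
\]
\end{lemma}

\begin{proof}
Multiply $\varphi$ by a smooth cutoff at $r\approx R$, and symmetrize the drift as in \eqref{gen}. By \eqref{T2}, the two-body kernel is $O(r^{-2}\rho^{-2})$ at infinity, uniformly in $R$. The terms with $e_l$ are $O(e_lr_l^{-3})$. So all series converge absolutely by \eqref{temp} and Lemma \ref{L_int}, and the cutoff can be removed. The partial sums of the resulting series are the stated expressions.
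\end{proof}

For $d\ge1$ put $a_j=d+r_j$ and
\[
p_d=\sum_j\frac1{a_j^2},\qquad q_d=\sum_j\Big(\frac1{r_j}-\frac1{a_j}\Big),\qquad
\Phi_d^\pm=\sum_j\frac{e_j^\pm}{a_j^2},\qquad\Phi_d=\frac{\Phi_d^++\Phi_d^-}2 .
\]
Until the $\Phi_d$ are known to be finite, their differences are understood termwise. For $\psi'(r)=-(d+r)^{-2}$, formula \eqref{T2} becomes
\begin{equation}\label{T2d}
T_2(r_j,r_l)=-\frac1{a_j^2}\Big(\frac1{r_l}-\frac1{a_l}\Big)-\frac1{a_l^2}\Big(\frac1{r_j}-\frac1{a_j}\Big).
\end{equation}
The right-hand side of \eqref{gen} then equals $-Z_d$, where
\[
Z_d=\theta p_dq_d+\theta\sum_j\frac1{r_ja_j^2}-(2-\theta)\sum_j\frac1{a_j^3}.
\]

In a finite Dyson Brownian motion, $\theta\sum_jx_{ij}^{-1}$ has the drift $-2\gamma\sum_jx_{ij}^{-3}$. Therefore, Lemma \ref{L_Ito} and \eqref{Newton} give
\begin{align}
\dd e_j&=-\partial_eD_j\,\dd t+\dd(\text{martingale}),\label{e_eq}\\
\dd(b_1-\theta q_1)&=\Big(\sigma-\theta Z_1+\theta\sum_je_j\big(r_j^{-2}-(1+r_j)^{-2}\big)\Big)\dd t+\dd(\text{martingale}).\label{top}
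\end{align}
These martingales have all moments, by \eqref{w_bound} and Lemma \ref{L_int}.

We also use the product rule of Nelson \cite{Ne}. Let $X$ have the forward drift $X^+$, with $X(t)$ being $\F^t$-measurable. Let $Y$ be a continuous function of $t$ and $x(t)$ whose drift in reversed time is $Y^-$. Suppose that the suprema of $|X|$, $|Y|$ and the integrals of $|X^+|$, $|Y^-|$ have all moments. Then
\begin{equation}\label{Nelson}
\E[XY](t)-\E[XY](s)=\E\int_s^t(X^+Y-XY^-)\,\dd u .
\end{equation}
To see this, write the increment over $[u,u']$ as $(X(u')-X(u))Y(u)+X(u')(Y(u')-Y(u))$. Condition the first term on $\F_u$ and the second on $\F^{u'}$, sum over a partition, and let its mesh tend to $0$.

Comparing \eqref{Nelson} for $X=G(x)$ and $Y=x_i$ with It\^o's product formula, we find that, at almost every time,
\begin{equation}\label{IBP}
\E\big[\partial_iG+G\,(b_i^++b_i^-)\big]=0
\end{equation}
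for all $i$ and all smooth compactly supported functions $G$ of finitely many coordinates. This is a statement about the conditional law of $x_i$ given the other coordinates. Hence, it extends to measurable $G$ which are $C^1$ in $x_i$, as long as $G$ and both terms are integrable. We call a time \emph{regular} if \eqref{IBP} holds and if $\sum_kk^{-C}g_k^{-1}$ and $\sum_je_j^\pm(1+r_j)^{-3}$ are integrable against every power of the variable $\K$ from \eqref{temp}. With $C$ large, almost all times are regular.

Take $G=\Gamma\,\partial_if$ in \eqref{IBP} and sum over $i$. At regular times this gives
\begin{equation}\label{static}
\E\Big[\Gamma\Big(\G f+\sum_j\frac{e_j^++e_j^-}2\,\psi'(r_j)\Big)+\frac12\nabla\Gamma\cdot\nabla f\Big]=0 .
\end{equation}
As in Lemma \ref{L_Ito}, we may take $f=q_d-q_{d'}$ with $1\le d'\le d$. Then
\begin{equation}\label{static2}
\E[\Gamma(\Phi_{d'}-\Phi_d)]=\E[\Gamma(Z_d-Z_{d'})]+\tfrac12\E[\nabla\Gamma\cdot\nabla(q_d-q_{d'})].
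\end{equation}
Below, $\Gamma$ is a smooth function of $\nu_c:=\sqrt c\,p_c$ for some $c\ge1$, and we use the bound $|\nabla\nu_c\cdot\nabla(q_d-q_{d'})|\le4\nu_cp_{d'}/c$.

\subsection{Estimates which are uniform in time}

Put
\[
\bar Z_d=\theta p_d(q_d-q_1)=\theta\nu_d\int_{1/d}^1\nu_{\lambda d}\,\lambda^{-1/2}\dd\lambda .
\]
From \eqref{temp}, $q_d\ge dp_d$, and $a_j^2\ge d(1+r_j)$ we get
\begin{equation}\label{Zbounds}
\nu_d\le\K,\qquad Z_d\ge\theta p_dq_d-2\nu_d\ge\theta\nu_d^2-2\nu_d,\qquad |Z_d-\bar Z_d|\le C(1+\nu_d)\,q_1/\sqrt d .
\end{equation}

\begin{lemma}\label{L_unif}
For $d\ge1$ and regular $t$, the following hold with constants that do not depend on time.
\begin{enumerate}[(a)]
\item $\|\nu_d(t)\|_p\le C_p$, and $\|q_1(t)\|_{4/3}+\|Z_1(t)\|_{5/4}+\E\Phi_1(t)\le C$.
\item $\E|\nu_d(s)-\nu_d(s')|\le C(1+|s-s'|)/\sqrt d$ for all $s,s'\in\rr$.
\item The limit $\Sigma=\lim_{d\to\infty}\E\bar Z_d(s)$ exists and is the same for all $s\in\rr$. One has $\E\Phi_d(t)=\Sigma-\E Z_d(t)$, and $\limsup_{t\to\infty}\E\Phi_{Kt^2}(t)\le CK^{-1/6}$ for $K\ge1$.
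\end{enumerate}
\end{lemma}

\begin{proof}
Taking $\Gamma=1$ and $d\to\infty$ in \eqref{static2} gives
\begin{equation}\label{PhiZ}
\E\Phi_{d'}(t)=\lim_{d\to\infty}\E\bar Z_d(t)-\E Z_{d'}(t).
\end{equation}
In particular, $\E\Phi_1$ is locally bounded. By Lemma \ref{L_Ito}, $p_d$ has the drift $\partial_dZ_d-2\sum_je_ja_j^{-3}$. Also, $|\partial_dZ_d|\le C(p_dq_d+q_1)/d$ and $|\nabla\nu_d|\le4\nu_d/d$. Hence,
\begin{equation}\label{slow}
\E|\nu_d(s')-\nu_d(s)|\le\frac C{\sqrt d}\int_s^{s'}\E[p_dq_d+q_1+\Phi_1]\,\dd u+\frac Cd\Big(\int_s^{s'}\E\nu_d^2\,\dd u\Big)^{1/2}.
\end{equation}
For fixed times this tends to $0$ as $d\to\infty$. Since $\nu_d\le\K$, we get $\bar Z_d(t)-\bar Z_d(0)\to0$ in every $L^p$. So $\limsup_{d\to\infty}\|\bar Z_d(t)\|_p$ is bounded uniformly in $t$.

Now use \eqref{static2} between the scales $d$ and $R\to\infty$, with $\Gamma=\nu_d^n$. Its left-hand side is non-negative, so
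\[
\E[\nu_d^nZ_d]\le\limsup_{R\to\infty}\E[\nu_d^n\bar Z_R]+2n\,\E\nu_d^{n+1}.
\]
By \eqref{Zbounds} and H\"older's inequality, this bounds all moments of $\nu_d$ uniformly in time. The case $n=0$, $d=1$ bounds $\E[p_1q_1]$, and \eqref{PhiZ} bounds $\E\Phi_1$.

Next, apply \eqref{static} with $\Gamma=1$ and $\psi'(r)=-(r+\delta)^{-1/2}\chi(r)$, where $\chi\ge0$ equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$. It gives $\E\,\G f\ge0$. For $r\le1$ we have $T_1(r)\le-\frac12(r+\delta)^{-3/2}$, because $2\theta\ge1$. For $r,\rho\le1$ we have $T_2\le0$. The remaining terms add up to at most $C(p_1+p_1q_1)$. Letting $\delta\to0$ yields $\E\sum_{r_j\le1}r_j^{-3/2}\le C$. Since
\[
q_1\le2p_1+(4p_1)^{1/3}\Big(\sum_{r_j\le1}r_j^{-3/2}\Big)^{2/3},\qquad |Z_1|\le C(1+p_1)q_1,
\]
part (a) follows. Inserting (a) into \eqref{slow} gives (b).

Interpolating between (a) and (b) gives $\E|\bar Z_d(s)-\bar Z_d(s')|\le C((1+|s-s'|)/\sqrt d)^{1/3}$. Together with \eqref{PhiZ} and $\E|Z_d-\bar Z_d|\le C/\sqrt d$, this proves (c).
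\end{proof}

\subsection{The monotonicity formula}

Put $\hat\Phi_d=\sum_{j\ge3}e_ja_j^{-2}$, and let $\Psi_d^\pm=\Phi_1^\pm-\Phi_d^\pm$ and $\Psi_d=\Phi_1-\Phi_d$.

\begin{proposition}\label{P_mono}
The function $\E\hat\Phi_1(t)$ is non-decreasing. If $d=d(t)\ge2$ is a deterministic $C^1$ function, then, for regular $s<t$,
\[
\E\hat\Phi_{d(t)}(t)-\E\hat\Phi_{d(s)}(s)\ge\int_s^t\E\Big[\Big(\theta\,(p_d-2d^{-2})_+-\frac{(\dot d)_+}{d-1}\Big)\Psi_d^+\Big]\dd u .
\]
\end{proposition}

\begin{proof}
Let $\psi'(r)=-(d+r)^{-2}\chi(r/R)$, where $\chi$ is smooth, non-increasing, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Then $\psi$ is convex. Put $f=\sum_{j\ge3}\psi(r_j)$. Apply \eqref{Nelson} to $X=e_j$ and $Y=-\psi'(r_j)$, use \eqref{e_eq}, and sum over $j\ge3$. At most $\K R^{3/2}$ terms are non-zero, so Lemma \ref{L_int} justifies the summation. In integrated form, we obtain
\begin{equation}\label{Bochner}
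\frac{\dd}{\dd t}\,\E\sum_{j\ge3}e_j|\psi'(r_j)|=\E\Big[\partial_e\G f+\sum_{j\ge3}\psi''(r_j)\,e_j^+e_j^--\sum_{j\ge3}e_j\,\partial_t\psi'(r_j)\Big].
\end{equation}
The middle term is non-negative by Theorem \ref{T_drift}(a). The last term is at least $-(\dot d)_+\Psi_d^+/(d-1)$, by the convexity of $(d+r)^{-2}$ in $d$. It remains to bound the derivative $\partial_e$ of
\begin{equation}\label{Gf3}
\G f=\sum_{j\ge3}\Big(T_1(r_j)+\theta\psi'(r_j)\Big(\frac1{r_2}+\frac1{r_j-r_2}\Big)\Big)+\theta\sum_{3\le j<l}T_2(r_j,r_l).
\end{equation}

First consider the terms in which all distances are at most $R$. Since $2\theta\ge1$,
\[
T_1'(r_j)=-\frac6{a_j^4}+\frac{2\theta}{r_j^2a_j^2}+\frac{4\theta}{r_ja_j^3}\ge-\frac3{a_j^4}.
\]
On the other hand, $e_j\ge e_2$ and $\frac1{r_2}+\frac1{r_j-r_2}\ge\frac4{r_j}$. Therefore,
\[
\partial_e\Big[\theta\psi'(r_j)\Big(\frac1{r_2}+\frac1{r_j-r_2}\Big)\Big]\ge\frac{4e_j}{a_j^4}+\frac{\theta e_2}{a_j^2r_2^2},
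\]
which absorbs the contribution of $T_1$. This is the reason for omitting $j=2$. Finally, \eqref{T2d} gives $\partial T_2(r_j,r_l)/\partial r_l\ge a_j^{-2}(r_l^{-2}-a_l^{-2})$. Thus, these terms contribute at least a non-negative quantity which, as $R\to\infty$, increases to
\[
\theta\sum_{l\ge2}e_l\big(r_l^{-2}-a_l^{-2}\big)\sum_{j\ge3,\,j\ne l}a_j^{-2}\ \ge\ \theta\,(p_d-2d^{-2})_+\Psi_d^+ .
\]

Now consider the terms involving a distance larger than $R$. The terms of \eqref{Gf3} containing $r_2$ still have a non-negative derivative, and $T_1'(r)\ge-Cr^{-4}$. The $n$-th derivative of $r^2\psi'(r)$ is $O((1+r)^{-n})$, uniformly in $R$. So the second formula in \eqref{T2} gives $|\partial_rT_2(r,\rho)|\le C/(r^2\rho(r+\rho))$ for $\rho\ge1$. For $\rho<1$ and $r>R$, the first formula and $\psi''\ge0$ give $\partial_rT_2\ge-Cr^{-3}$. Summing over $\rho$ with \eqref{temp}, these terms contribute at least
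\[
-\K\sum_le_l\,r_l^{-2}\,(R\vee r_l)^{-1/2}.
\]
For $R=1$ this is integrable over time and probability. Indeed, the part with $r_l\le1$ is covered by Lemma \ref{L_int}. For the shell $2^n\le r_l\le2^{n+1}$, use $\E\Phi_1\le C$ on $\{\K\le2^{n/4}\}$ and Lemma \ref{L_int} on the complement. By dominated convergence these terms disappear as $R\to\infty$. Monotone convergence in the remaining terms of \eqref{Bochner} gives both claims.
\end{proof}

\subsection{Proof of Theorem \ref{T_drift}(b)}

For a function $h$ defined at large times, write
\[
\langle h\rangle=\limsup_{T\to\infty}\frac1{\log T}\int^Th(t)\,\frac{\dd t}t .
\]
Fix $\eps\in(0,1)$ and let $d=\eps t^2$. Let $\Gamma_t=\chi(\nu_d(t)/\sqrt\eps)=\chi(tp_d(t))$, where $\chi$ is smooth, takes values in $[0,1]$, and equals $1$ on $[0,8]$ and $0$ on $[9,\infty)$. Thus, $\Gamma_t$ detects that there are few curves near the top one.

\medskip

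\noindent\emph{Step 1: consequence of the monotonicity.} If $\Gamma_t<1$, then $\theta p_d\ge4/t$. So, for large $t$, the coefficient of $\Psi_d^+$ in Proposition \ref{P_mono} is at least $(1-4\Gamma_t)/t$. The same holds for the reversed ensemble, for which $d$ decreases. The left-hand sides are bounded by Lemma \ref{L_unif}(a). Adding the two inequalities and using \eqref{static2}, whose gradient term tends to $0$, we get
\begin{equation}\label{step1}
\langle\E\Psi_d\rangle\le4\langle\E[\Gamma_t\Psi_d]\rangle=4\langle\E[\Gamma_t(Z_d-Z_1)]\rangle .
\end{equation}

\noindent\emph{Step 2: the term $Z_d$.} If $\Gamma_t>0$, then $\bar Z_d\le9\theta\sqrt\eps\int_{1/d}^1\nu_{\lambda d}\lambda^{-1/2}\dd\lambda$. The integral is bounded in $L^4$, so
\begin{equation}\label{step2}
\E[\Gamma_t(Z_d-\sigma/\theta)]\le C\,\E[\Gamma_t\bar Z_d^4]+o(1)\le C\eps^2+o(1).
\end{equation}

\noindent\emph{Step 3: the term $Z_1$.} Here we use \eqref{parabola}. Fix a small $\delta>0$, put $h=\delta s$, and let $\chi_s$ be the tent function on $[s,s+2h]$ with unit integral. Integrate \eqref{top} against $\Gamma_s\chi_s$ and drop the non-negative sum. Then
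\[
\E\Big[\Gamma_s\int\chi_s(\sigma-\theta Z_1)\,\dd t\Big]\le-\E\Big[\Gamma_s\int\dot\chi_s(b_1-\theta q_1)\,\dd t\Big].
\]
The right-hand side is at most $h^{-2}\E|x_1(s+2h)-2x_1(s+h)+x_1(s)|+C/h$, which tends to $0$ as $s\to\infty$.

By Lemma \ref{L_unif}(b) and $|\partial_d\nu_d|\le C\nu_d/d$, we have $\E|\Gamma_t-\Gamma_s|\le C_\eps\delta+o(1)$ for $t\in[s,s+2h]$. As $Z_1$ is bounded in $L^{5/4}$, replacing $\Gamma_s$ by $\Gamma_t$ costs at most $C_\eps\delta^{1/5}+o(1)$. Integrate against $\dd s/s$, note that $\int\chi_s(t)\,\dd s/s=(1+O(\delta))/t$, and let $\delta\to0$. The result is
\begin{equation}\label{step3}
\langle\E[\Gamma_t(\sigma/\theta-Z_1)]\rangle\le0 .
\end{equation}

\noindent\emph{Step 4: conclusion.} By \eqref{step1}--\eqref{step3}, $\langle\E\Psi_{\eps t^2}\rangle\le C\eps^2$. The function $d\mapsto\Psi_d$ is concave and vanishes at $d=1$. Hence, $\langle\E\Psi_{Kt^2}\rangle\le CK\eps$ for every $K\ge1$. Since $\eps$ is arbitrary, $\langle\E\Psi_{Kt^2}\rangle=0$. Now $\Phi_1=\Psi_{Kt^2}+\Phi_{Kt^2}$, so Lemma \ref{L_unif}(c) with $K\to\infty$ gives $\langle\E\Phi_1\rangle=0$.

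The non-negative function $\E\hat\Phi_1\le2\E\Phi_1$ is non-decreasing by Proposition \ref{P_mono}, so it vanishes identically. Thus, $e_j=0$ for $j\ge3$, and $0\le e_2\le e_3=0$. \qed

\section{Identification of the ensemble}\label{S_ident}

We now assume \eqref{parabola} as $t\to\pm\infty$, so that $e^+=e^-=0$. By Lemma \ref{L_unif}(c), $\E Z_1=\Sigma$ at regular times. Then \eqref{top} gives $\E x_1(t)=(\sigma-\theta\Sigma)t^2/2+O(1+|t|)$, whence $\theta\Sigma=\sigma$. All our hypotheses survive conditioning on a tail event of positive probability. Therefore,
\begin{equation}\label{Sigma}
\lim_{d\to\infty}\theta\,\E[\mathbf 1_A\bar Z_d(t)]=\sigma\,\pp(A),\qquad A\in\T,\quad t\in\rr .
\end{equation}

Put
\[
m(z)=\sum_j\Big(\frac1{z-x_j}+\frac{x_j}{1+x_j^2}\Big),\qquad m_i=\lim_{z\to x_i}\Big(m(z)-\frac1{z-x_i}\Big).
\]
The vanishing of $e^\pm$ means that $b_i^\pm=\theta m_i+c^\pm$, with $c^\pm$ independent of $i$. By \eqref{w_bound}, $|c^\pm|\le\K$. At a regular time $t$, define
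\[
u=\tfrac12\E[c^++c^-\,|\,x(t)],\qquad S(z)=\theta m(z)+u,\qquad P=S^2+(\theta-1)S' .
\]
Call a function $G$ of $x(t)$ \emph{admissible} if it is $C^1$ in each coordinate and $|G|+\sum_i|\partial_iG|$ has all moments. The next lemma derives the loop equations. For characterizations of point processes by such equations see \cite{Loop}; we only need a local law.

\begin{lemma}\label{L_loop}
At a regular time, $S(z)$ is admissible, with $\partial_iS(z)=\theta(z-x_i)^{-2}$. There is a real $\T$-measurable variable $\zeta=\zeta(t)$, with all moments and with $\partial_i\zeta=0$, such that $Q(z)=P(z)-\theta^2(z-\zeta)$ satisfies
\begin{equation}\label{loop}
\E[G\,Q(z)]=-\theta\,\E\sum_i\frac{\partial_iG}{z-x_i},\qquad\Im z>0,
\end{equation}
for admissible $G$. Moreover, $\|Q^{(n)}(\ii y)\|_p\le C_p\,y^{-1/2-n}$ for $n\le2$ and $y\ge1$.
\end{lemma}

\begin{proof}
Apply \eqref{IBP} to $G\,(z-x_i)^{-3}$ times a smooth cutoff in $x_i$, first for bounded $G$. Sum over $i$, symmetrize, and remove the cutoff as in Lemma \ref{L_Ito}. This gives
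\begin{equation}\label{loop2}
\E[G\,P''(z)]=-2\theta\,\E[\mathsf DG],\qquad\mathsf D=\sum_i(z-x_i)^{-3}\partial_i .
\end{equation}
Real $z$ are allowed if $G$ vanishes for $x_1>z-1$.

\medskip

\noindent\emph{Step 1: dependence of $u$ on the coordinates.} For large real $L$, put $\pi_n=\sum_i(L-x_i)^{-n}$. Then $P''(L)=4\theta\pi_3(u-u_L)$, where
\[
u_L=S_L-\theta m(L),\qquad S_L=\frac{3(\theta-1)\pi_4-\theta\pi_2^2}{2\pi_3}.
\]
In \eqref{loop2} take $z=L$ and $G=\chi(x_1)\tanh(u_L-H)/\pi_3$. Here $\chi$, with values in $[0,1]$, and $H$ are smooth and compactly supported, and $H$ depends on finitely many coordinates. On the support of $\chi$,
\[
|\mathsf D\pi_n|\le CL^{-4}\pi_n,\quad|\mathsf DS_L|\le CL^{-4}(1+|S_L|),\quad|\mathsf Dm(L)|\le\K L^{-3},\quad|m(L)|\le\K L^{1/2}.
\]
The last bound implies $|S_L|\cosh^{-2}(u_L-H)\le\K L^{1/2}$. Hence, $|\mathsf DG|\le\K/(L^3\pi_3)$. This tends to $0$ in $L^1$, since $L^3\pi_3\to\infty$ and $L^3\pi_3$ is bounded below on the support of $\chi$. It follows that
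\[
\limsup_{L\to\infty}\E\big[\chi(x_1)(u_L-H)\tanh(u_L-H)\big]\le\E|u-H| .
\]
Choosing $H$ close to $u$ shows that $u_L\to u$ in probability. In particular, $S_L=O(L^{1/2})$ in probability, and
\[
S(z)-\sum_{i\le n}\frac\theta{z-x_i}=\lim_{L\to\infty}\Big[\sum_{i>n}\Big(\frac\theta{z-x_i}-\frac\theta{L-x_i}\Big)+S_L\Big].
\]
Replacing $x_1,\dots,x_n$ by $0$ multiplies each $\pi_k$ by $1+O(1/L)$, and so changes $S_L$ by $o(1)$. Thus, the left-hand side is a function of $(x_i)_{i>n}$. This proves the first claim.

\medskip

\noindent\emph{Step 2: integration of \eqref{loop2}.} At $z=\ii y$, we have $|S^{(n)}|\le\K y^{1/2-n}$, $|\partial_iP''|\le\K y^{-7/2}$, and $\sum_i|z-x_i|^{-3}\le\K y^{-3/2}$. Taking $G=\overline{P''}\,|P''|^{2n-2}$ in \eqref{loop2} and using H\"older's inequality gives $\|P''(\ii y)\|_{2n}\le C_ny^{-5/2}$. Integrating twice from $\ii\infty$, we find $\mathfrak a$, $\mathfrak b$ such that $Q=P-\mathfrak az-\mathfrak b$ obeys the stated bounds.

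Removing finitely many poles from $S$ changes $P(\ii y)$ by $O(y^{-1/2})$. So $\mathfrak a$ and $\mathfrak b$ are functions of $(x_i)_{i>n}$ for every $n$. The difference of the two sides of \eqref{loop} is affine in $z$ by \eqref{loop2}, and it tends to $0$ at $\ii\infty$. Hence, \eqref{loop} holds. Take there $G=\chi(x_1)H(\mathfrak a,\mathfrak b)$ with a bounded real $H$, and let $z$ tend to large real values. The imaginary part of the identity shows that $\mathfrak a$ and $\mathfrak b$ are real.

\medskip

\noindent\emph{Step 3: the value of $\mathfrak a$.} As $y\to\infty$, the functions $y^{-1/2}S(yz)$ form a normal family on $\mathbb C\setminus(-\infty,0]$. Their squares converge to $\mathfrak az$ in probability on the upper imaginary axis. Each limit is real on $(0,\infty)$ and has a non-positive imaginary part for $\Im z>0$. So $\mathfrak a\ge0$ and the limit is $-\sqrt{\mathfrak az}$. Since $\theta p_d=-S'(x_1+d)-\theta d^{-2}$, we get $\nu_d\to\sqrt{\mathfrak a}/2\theta$ and $\theta\bar Z_d\to\mathfrak a/2$. Now \eqref{Sigma} gives $\mathfrak a=2\sigma=\theta^2$. It remains to set $\zeta=-\mathfrak b/\theta^2$.
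\end{proof}

\begin{lemma}\label{L_like}
Along any sequence of regular times, the functions $-S(z+\zeta)/\theta$ satisfy the bounds in Proposition \ref{P_HZ}(ii) with $\mathfrak d=1/2$ and tight constants.
\end{lemma}

\begin{proof}
All constants in this proof are uniform in time. Since $\partial_i\zeta=0$, we may substitute $z+\zeta$ for $z$ in \eqref{loop}, and so assume $\zeta=0$. Let $\eta=\Im z\ge1/2$. The identity $\theta\sum_i|z-x_i|^{-2}=|\Im S|/\eta$ gives $|S'|\le|S|/\eta$ and $\sum_i|\partial_iQ|/|z-x_i|\le C(1+|S|)^2/\eta^2$. Following \cite{BMP}, take $G=\bar Q|Q|^{2n-2}$ in \eqref{loop} to get
\begin{equation}\label{self}
\|S^2-\theta^2z\|_{2n}\le C_n(1+\|S\|_{2n})/\eta .
\end{equation}
This implies $\|S\|_{2n}\le C_n|z|^{1/2}$. Since $\Im S<0$, we also have $|S-\theta\sqrt z|\ge\theta\,\Im\sqrt z$. The mean value inequality for analytic functions and a union bound over small discs now give
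\begin{equation}\label{local}
|S(z)+\theta\sqrt z|\le\mathcal C\,\frac{|z|^{1/2+1/20}}{\eta\,\Im\sqrt z}\qquad\text{for all }z\text{ with }\eta\ge1,
\end{equation}
where the moments of $\mathcal C$ are bounded uniformly in time.

Next, we locate the top curve. Put $y=(1+|x_1|)^{1/3}$ and $z=x_1+\ii y$. The real number $\theta m_1+u$ differs from $S(z)$ by at most $C(1+q_y)\le C(1+q_1+yp_1)$. Add the real and imaginary parts in \eqref{local}, and use $\Re\sqrt z+\Im\sqrt z\ge|z|^{1/2}$. This yields
\[
\theta m_1+u\le-\theta|x_1|^{1/2}+C(1+\mathcal C+p_1)(1+|x_1|)^{2/5}+Cq_1 .
\]
The left-hand side has mean zero, by \eqref{IBP} with $G=1$. So Young's inequality and Lemma \ref{L_unif}(a) give $\E|x_1|^{1/2}\le C$.

For $\Re z\le\Im z$, the required bound follows from \eqref{local}. For $\Re z>\Im z\ge1$, it suffices to bound $z^{3/4}(S+\theta\sqrt z)$. This function is analytic and of polynomial growth in the sector $|\arg(z-|x_1|-1)|\le\pi/3$. On the boundary of the sector it is bounded in terms of $\mathcal C$, $x_1$, and $p_1$. This follows from \eqref{local} and, near the vertex, from $|S'|\le\theta(1+p_1)$. The Phragm\'en--Lindel\"of principle extends the bound to the sector. The remaining $z$ form a bounded set, on which \eqref{local} applies.
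\end{proof}

\begin{proof}[Proof of Theorem \ref{T_main}]
Consider
\[
S^+(z)=\theta m(z)+c^+=b_1+\frac\theta{z-x_1}+\theta\sum_{j\ge2}\Big(\frac1{z-x_j}-\frac1{r_j}\Big).
\]
By \eqref{Newton} and Lemma \ref{L_Ito},
\begin{equation}\label{SDE}
\dd S^+=\Big(\sigma-\tfrac12\partial_z\big((S^+)^2+(\theta-1)\partial_zS^+\big)\Big)\dd t+\theta\sum_i\frac{\dd B_i}{(z-x_i)^2}+\dd M,
\end{equation}
where $M$ is a square integrable martingale that does not depend on $z$. At regular times put $v^\pm=c^\pm-u$. Then $S^+=S+v^+$, and the drift in \eqref{SDE} equals $-\frac12Q'-v^+S'$.

Let $z=\ii y$ with $y\to\infty$. The bounds on $Q$, $Q'$, $Q''$ in Lemma \ref{L_loop} give, in probability,
\[
S=-\theta z^{1/2}+o(1),\quad S'=-\tfrac\theta2z^{-1/2}-\tfrac\theta4\zeta z^{-3/2}+o(y^{-3/2}),\quad S''=\tfrac\theta4z^{-3/2}+o(y^{-3/2}).
\]
Integrate \eqref{SDE} between regular times $s<t$ and let $y\to\infty$. Then do the same with the $z$-derivative of \eqref{SDE}, multiplied by $z^{3/2}$. The stochastic integrals vanish in both limits, and the bounds $\|S^{(n)}\|_p\le C_py^{1/2-n}$ allow us to pass to the limit in the time integrals. We obtain
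\[
v^+(t)-v^+(s)=M(t)-M(s),\qquad\zeta(t)-\zeta(s)=\int_s^tv^+ .
\]
The same argument for the reversed ensemble shows that $v^-$ is a backward martingale and that $\zeta(t)-\zeta(s)=-\int_s^tv^-$. So $v^+=-v^-$ at almost all times. Consequently, $v^+(t)-v^+(s)$ is orthogonal to both $v^+(s)$ and $v^+(t)$, and hence vanishes. Thus, $M$ is constant, and $\zeta(t)=\zeta_0+vt$ with $\T$-measurable $\zeta_0$ and $v=v^+$.

Define, for all $t\in\rr$,
\[
Y_{\theta t}(z)=-\big(S_t^+(z+\zeta_0+vt)-v\big)/\theta .
\]
Since $\sigma=\theta^2/2$ and $\frac{1-\theta}{2\theta}=\frac{2-\beta}{2\beta}$, equation \eqref{SDE} turns into condition (i) of Proposition \ref{P_HZ}. Condition (ii) is Lemma \ref{L_like}. Both persist after conditioning on any $A\in\T$ of positive probability, because $\T\subset\F_t$ for all $t$. Hence, given any such $A$, the curves $x_i(t)-\zeta_0-vt$ have the law of $\mathcal A_i^\beta(\theta t)$. They are therefore independent of $\T$, and in particular of $(\zeta_0,v)$.
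\end{proof}

\begin{proof}[Proof of Corollary \ref{C_tail}]
If $x$ is stationary, then \eqref{parabola} holds, and the tightness of $x_1(t)$ forces $v=0$. This is the last claim. By Proposition \ref{P_Airy}, it applies to $\cL=\cL^\beta$. In that case, adding the independent variable $\zeta_0$ does not change the law of $x_1(0)$, so $\zeta_0=0$. The previous proof then shows that $\cL^\beta$ is independent of its own tail $\sigma$-algebra, which must be trivial. Finally, $\pp(A\,|\,\mathcal E_n)\to\pp(A)$ for every event $A$. A large time shift of an event depending on a compact time interval lies in $\mathcal E_n$, so $\mathcal A^\beta$ is mixing.
\end{proof}

\appendix

\section{The Gibbs property of the Airy$_\beta$ line ensemble}\label{S_app}

Here we prove Proposition \ref{P_Airy}. Let $x^N$ be as in \eqref{DBM}, and let $x_i(t)=\mathcal A^\beta_i(\theta t)$ be its limit. In this section the moments of $\K$ are bounded uniformly in $N$.

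\medskip

\noindent\emph{Temperedness.} The diffusion $x^N$ is reversible. By the forward-backward decomposition of \cite{LZ}, $2(x_k^N(t)-x_k^N(s))$ is a difference of increments of two standard Brownian motions. Kolmogorov's criterion and a union bound give
\begin{equation}\label{Holder}
|x_k^N(t)-x_k^N(s)|\le\K k^{1/10}|t-s|^{1/4}.
\end{equation}

Put $S_N=\theta\sum_j(z-x_j^N(0))^{-1}-\omega(z+2N^{2/3})$. Integration by parts in the density of the Gaussian $\beta$ ensemble gives \eqref{loop} with
\[
Q=S_N^2+(\theta-1)(S_N'+\omega)-\theta^2z-\omega^2z^2 .
\]
The derivation of \eqref{self} then shows that $\|S_N^2-\theta^2z-\omega^2z^2\|_p\le C_p$ for $z=\ii y$ and $1\le y\le N^{2/3}$. The number of particles in $[-y,y]$ is at most $2y|S_N(\ii y)|/\theta$, and also at most $N$. By a union bound over dyadic $y$, it is at most $\K y^{3/2}$ for all $y\ge1$. This bound and \eqref{Holder} pass to the limit.

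The $-x_k(0)$ are the eigenvalues of the stochastic Airy operator \cite{RRV}. The min-max principle with $k$ disjoint translates of a bump function bounds $-x_k(0)$ by $C+k$ plus a maximum of $k$ identically distributed Gaussian variables. Also, $\E e^{x_1(0)}$ is at most the expected trace of the stochastic Airy semigroup at time $2$, which is finite by \cite{GS}. Together with \eqref{Holder}, these bounds give \eqref{temp}. They also show that the tails of $\sum_j(1+x_j^N(t)^2)^{-1}$ are small in probability, uniformly in $N$ and locally uniformly in $t$.

\medskip

\noindent\emph{Non-intersection.} At a fixed time the $x_i$ are distinct, since the spectrum of the stochastic Airy operator is simple. Fix $m$, $\delta>0$, and a rational $t_0$, and assume that the first $m$ gaps of $x^N(t_0)$ are at least $\delta$. Run $x^N$ until the time $t_0+1$, or until $x_1^N-x_m^N$ or $\sum_{j>m}(x_m^N-x_j^N)^{-2}$ exceeds $1/\delta$. Up to that moment, the gaps between the first $m$ curves evolve as in Dyson Brownian motion of $m$ particles with an additional drift, which is bounded uniformly in $N$.

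That process has no collisions for $\beta\ge1$. So, by Girsanov's theorem, the probability that one of these gaps gets below $\eps$ tends to $0$ as $\eps\to0$, uniformly in $N$. Now suppose that $x_k(t)=x_{k+1}(t)$ in the limit. There is an $m>k$ with $g_m(t)>0$, and the preceding estimate applies with a rational $t_0$ slightly less than $t$ and a small $\delta$. Hence, collisions have probability zero.

\medskip

\noindent\emph{Resampling.} Apply \eqref{Girs} with $\Pi=\prod_{i<j}x_{ij}^\theta\exp(-\frac\omega2\sum_i(x_i+2N^{2/3})^2)$. Up to a constant,
\[
\frac{\Delta\Pi}{2\Pi}=\gamma\sum_{i<j}x_{ij}^{-2}+\sigma\sum_ix_i+\frac{\omega^2}2\sum_ix_i^2 .
\]
So $x^N$ has the Gibbs property with the corresponding weight $W_N$. Let $\tilde x^N$ be obtained from $x^N$ by replacing the first $k$ curves on $[t_1,t_2]$ by independent Brownian bridges with the same endpoints. The Gibbs property says that the measure $W_N(\tilde x^N)\,\dd\pp$ is invariant under exchanging $x^N$ and $\tilde x^N$.

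Test this against a bounded continuous function which vanishes unless, on $[t_1,t_2]$ and in both configurations, the first $k+1$ curves are bounded by $1/\delta$ and $\delta$-separated, and $\sum_{j>k}(1+x_j^2)^{-1}\le1/\delta$. There the $W_N$ are bounded and, by the tail estimate above, converge to the weight $W$ given by \eqref{weight} times $\exp(-\sigma\int\sum_{i\le k}x_i\,\dd t)$. Let $N\to\infty$ and then $\delta\to0$. Since $x$ is non-intersecting, $W(\tilde x)\,\dd\pp$ is invariant under the exchange.

Let $\pi$ be the conditional law of the resampled curves and $\mathbb B$ the law of the bridges. We have shown that $\pi\otimes W\mathbb B=W\mathbb B\otimes\pi$. As $W\mathbb B$ is non-zero and $\sigma$-finite, it is a finite multiple of $\pi$. Subtracting the parabola gives Definition \ref{D_Gibbs}. \qed

\end{document}
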